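\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\scrA{{\mathcal A}}
\def\scrB{{\mathcal B}}
\def\scrE{{\mathcal E}}
\def\scrF{{\mathcal F}}
\def\scrN{{\mathcal N}}
\def\meas{\operatorname{meas}}

\begin{document}

\title{Quadratic polynomials modulo one in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weyl's inequality shows that the first $N$ values of a generic quadratic polynomial are equidistributed modulo one in all intervals of length $N^{-1/2+\epsilon}$. We pass this square-root barrier. For almost every $\alpha$, the values $\alpha n^2+\beta n$ are shown to be equidistributed in all intervals of length $N^{-3/5+\epsilon}$, uniformly in $\beta$. For these $\alpha$, the exponent $\frac12$ in Schmidt's theorem on small fractional parts thus improves to $\frac35$, even with an arbitrary constant term. The largest gap is almost surely $O(N^{-2/3+\epsilon})$ for the sequence $\alpha n^2$, and $O(N^{-3/4+\epsilon})$ when $\beta$ is random as well.
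\end{abstract}

\maketitle

\section{Introduction}

{\em Small fractional parts} of quadratic polynomials have been studied since the work of Hardy and Littlewood; see \cite{Baker} for the history. Write $\|t\|$ for the distance from $t$ to the nearest integer. Heilbronn \cite{Heilbronn} for $\beta=0$, and Schmidt \cite{Schmidt} in general, proved that
\begin{equation}\label{HS}
\min_{1\leq n\leq N}\|\alpha n^2+\beta n\|\ll_\epsilon N^{-1/2+\epsilon}
\end{equation}
for all real $\alpha,\beta$. The expected exponent is $1$. Zaharescu \cite{Zaharescu} reached $\frac47$ for $\beta=0$, by an argument that relies on the absence of lower order terms.

The exponent $\frac12$ also governs the counting function
\begin{equation}
A_N(\alpha,\beta;I)=\#\{1\leq n\leq N:\ \alpha n^2+\beta n\in I\},
\end{equation}
where $I$ is an arc of $\TT=\RR/\ZZ$. For almost every $\alpha$, the inequalities of Weyl and Erd\H{o}s--Tur\'an give
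\begin{equation}\label{ET}
A_N(\alpha,\beta;I)=N|I|+O_{\alpha,\epsilon}(N^{1/2+\epsilon})
\end{equation}
uniformly in $\beta$ and $I$. For fixed arcs the square root is the true order; indeed Marklof \cite{Marklof} has shown that, for $\beta=0$, the error term divided by $\sqrt N$ has a limit distribution. For $|I|\leq N^{-1/2}$, however, (\ref{ET}) does not even show that $I$ is visited.

The Poisson conjecture for quadratic sequences \cite{RS}, \cite{RSZ} suggests that all arcs of length $N^{-1+\epsilon}$ are visited. The known results on low order correlations \cite{Pellegrinotti}, \cite{RS}, \cite{MY}, \cite{TW} describe typical short arcs rather than every arc. The metric results of \cite{WooleyP}, \cite{CS}, in which some coefficients are generic and the others arbitrary, pass through bounds for individual Weyl sums and therefore stop at $\frac12$. To our knowledge, no exponent beyond $\frac12$ was available for the largest gap, even for almost all $\alpha$ and $\beta=0$.

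This paper shows that the barrier can be passed. We prove in Sect.~\ref{secMain} that, for almost every $\alpha$,
\begin{equation}
A_N(\alpha,\beta;I)\sim N|I| \qquad\text{uniformly for } \beta\in\RR,\ |I|\geq N^{-3/5+\epsilon}.
\end{equation}
In particular
\begin{equation}
\sup_{\beta,\gamma\in\RR}\ \min_{1\leq n\leq N}\|\alpha n^2+\beta n+\gamma\|\ll_{\alpha,\epsilon}N^{-3/5+\epsilon}.
\end{equation}
For each $\epsilon$ the exceptional $\alpha$ form a set of Hausdorff dimension less than one. The exponent rises to $\frac34$ for almost every pair $(\alpha,\beta)$, and we obtain $\frac23$ for the sequence $\alpha n^2$ in Sect.~\ref{secMono}. We do not reach the conjectured exponent $1$, and we do not improve (\ref{HS}) for every $\alpha$.

The point is to treat the Weyl sums of all multiples of the polynomial together. We do this in Sect.~\ref{secMoment} by averaging over congruence classes of growing level. The outcome is a sixth moment inequality, which yields a large deviation estimate in Sect.~\ref{secDev}. The inequality is an arithmetic counterpart of the refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite{GIOW}, and of its version for the cone \cite{GGGHMW}. Its only input is a known decoupling theorem for congruences, whose proof is included as an appendix (Section \ref{app}).

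\section{A weighted sixth moment}\label{secMoment}

Put $e(t)=\exp(2\pi i t)$. For $\theta=(\alpha,\beta,\gamma)\in\TT^3$ let
\begin{equation}
P_\theta(n)=\alpha n^2+\beta n+\gamma\in\TT .
\end{equation}
If $r$ and $d\neq0$ are integers, the coefficients of $m\mapsto P_\theta(r+dm)$ are obtained from $\theta$ by a nonsingular integer matrix. They are hence uniformly distributed in $\TT^3$ whenever $\theta$ is. The same holds for the coefficients of $dP_\theta$.

Given an integer $H\geq0$ and a finitely supported complex sequence $(c_m)_{m\in\ZZ}$, define for $0\leq h\leq H$
\begin{equation}\label{fdef}
f_{h,\xi}(a,b)=\sum_{m\equiv\xi\bmod 3^h}c_m\, e\Big(\frac{am^2+bm}{9^H}\Big),\qquad f=f_{0,0}.
\end{equation}
We write $\EE$ for the average over $a,b\bmod 9^H$, and $\|\cdot\|_6$ for the associated $L^6$ norm. Let $T(H)$ be the least constant such that
\begin{equation}\label{Tdef}
\|f\|_6^6\leq T(H)\Big(\sum_{\xi\bmod 3^H}\|f_{H,\xi}\|_6^2\Big)^3
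\end{equation}
for all $(c_m)$. By Theorem \ref{dec} in the appendix, $T(H)\ll_\lambda 3^{\lambda H}$ for every $\lambda>0$.

Below, $\scrN$ denotes a set of $N\geq2$ consecutive integers, and $0/0$ is read as $0$.

\begin{lem}\label{moment}
For every $\epsilon>0$ there is an integer $B\geq1$ with the following property. Let $\psi:\TT\to\CC$ and $w:\TT\to[0,\infty)$ be bounded measurable functions such that, for all $t$,
\begin{equation}\label{hyp}
\begin{gathered}
\psi(t)+\psi(t+\tfrac13)+\psi(t+\tfrac23)=0,\\
w(t+3^{-B})=w(t),\qquad |\psi(t)|\leq\min\{1,w(t)\}.
\end{gathered}
\end{equation}
Then
\begin{equation}\label{six}
\int_{\TT^3}\frac{\big|\sum_{n\in\scrN}\psi(P_\theta(n))\big|^6}{\big(\sum_{n\in\scrN}w(P_\theta(n))\big)^2}\,d\theta
\ll_\epsilon N^{1+\epsilon}\int_\TT w(t)\,dt .
\end{equation}
\end{lem}

\begin{proof}
Fix $H\geq1$ with $T(H)\leq3^{\epsilon H}$, and put $B=2H$. We first confine the frequencies of $\psi$ to one residue class, in analogy with the passage from the cone to the parabola due to Pramanik and Seeger \cite{PS}. Write $\psi=\sum_{k\bmod 9^H}\psi_k$ with
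\begin{equation}
\psi_k(t)=9^{-H}\sum_{j\bmod 9^H}\psi(t+j9^{-H})\,e(-kj9^{-H}).
\end{equation}
By (\ref{hyp}), $|\psi_k|\leq\min\{1,w\}$, and $\psi_k=0$ if $3\mid k$. The number of terms depends only on $\epsilon$. We may thus assume that
\begin{equation}\label{char}
\psi(t+9^{-H})=e(k9^{-H})\,\psi(t)\qquad\text{for some $k$ with } 3\nmid k .
\end{equation}

For $\scrA\subset\scrN$ set
\begin{equation}
X_\scrA=\sum_{n\in\scrA}\psi(P_\theta(n)),\qquad
Y_\scrA=\sum_{n\in\scrA}w(P_\theta(n)),\qquad
\Phi(\scrA)=\int_{\TT^3}\frac{|X_\scrA|^6}{Y_\scrA^2}\,d\theta .
\end{equation}
Suppose that $\scrA=\scrN\cap(r+d\ZZ)$, and let $\scrA_\xi$ consist of those $n=r+dm\in\scrA$ with $m\equiv\xi\bmod3^H$. We claim that
\begin{equation}\label{step}
\Phi(\scrA)\leq T(H)\sum_{\xi\bmod 3^H}\Phi(\scrA_\xi).
\end{equation}

The polynomial $\widetilde P(m)=P_\theta(r+dm)$ has uniformly distributed coefficients. The integrals in (\ref{step}) are therefore unchanged if we replace it by $\widetilde P(m)+(am^2+bm)9^{-H}$ and average over $a,b$. Fix $\widetilde P$. Since $w$ has period $9^{-H}$, the sums $Y_\scrA$ and $Y_{\scrA_\xi}$ do not depend on $a,b$. By (\ref{char}), the sums $X_\scrA$ and $X_{\scrA_\xi}$ become $f(ka,kb)$ and $f_{H,\xi}(ka,kb)$, where $c_m=\psi(\widetilde P(m))$ if $r+dm\in\scrN$, and $c_m=0$ otherwise. As $k$ is invertible modulo $9^H$, (\ref{Tdef}) and H\"older's inequality give
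\begin{equation}
\EE|X_\scrA|^6\leq T(H)\Big(\sum_\xi\big(\EE|X_{\scrA_\xi}|^6\big)^{1/3}\Big)^3
\leq T(H)\Big(\sum_\xi Y_{\scrA_\xi}\Big)^2\sum_\xi\frac{\EE|X_{\scrA_\xi}|^6}{Y_{\scrA_\xi}^2}.
\end{equation}
Classes with $Y_{\scrA_\xi}=0$ have $X_{\scrA_\xi}=0$ and play no role. We divide by $Y_\scrA^2=(\sum_\xi Y_{\scrA_\xi})^2$ and integrate over $\widetilde P$ to obtain (\ref{step}).

Start from $\scrA=\scrN$ and apply (\ref{step}) repeatedly. After $s=\lceil\log N/\log3^H\rceil$ steps, every set has at most one element. Since $|\psi|^6\leq w^3$, we have $\Phi(\{n\})\leq\int_\TT w$. The estimate $T(H)^s\leq3^{\epsilon H}N^\epsilon$ now yields (\ref{six}).
\end{proof}

\section{Large deviations}\label{secDev}

If an arc is expected to contain $L$ points, the second moment shows that it is empty with probability at most $L^{-1}$. Lemma \ref{moment} improves this to essentially $L^{-3}$.

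\begin{thm}\label{dev}
Let $I\subset\TT$ be an arc with $L:=N|I|\geq1$, and let $N^{-1}\leq\eta\leq1$. Then, for every $\epsilon>0$,
\begin{equation}
\meas\Big\{\theta\in\TT^3:\ \big|\#\{n\in\scrN: P_\theta(n)\in I\}-L\big|>\eta L\Big\}
\ll_\epsilon \frac{N^\epsilon}{\eta^6L^3}.
\end{equation}
\end{thm}

\begin{proof}
For $j\geq0$ put
\begin{equation}
\chi_j(t)=3^{-j}\sum_{a\bmod3^j}1_I(t+a3^{-j}),\qquad S_j(\theta)=\sum_{n\in\scrN}\chi_j(P_\theta(n)).
\end{equation}
Then $S_0$ is the counting function in question, and $|S_j-L|\leq3^{-j}N$.

Let $B$ be as in Lemma \ref{moment}. The function $\chi_j$ has period $3^{-j}$, so we may define $\psi$ and $w$ on $\TT$ by
\begin{equation}
\psi(3^jt)=\chi_j(t)-\chi_{j+1}(t),\qquad w(3^jt)=3^B\chi_{j+B}(t).
\end{equation}
These satisfy (\ref{hyp}). Indeed, $\chi_{j+1}$ is the mean of the translates of $\chi_j$ by multiples of $3^{-j-1}$, and both $\chi_j$ and $\chi_{j+1}$ lie between $0$ and $\min\{1,3^B\chi_{j+B}\}$. Since $3^j\theta$ is uniformly distributed and $\int_\TT w=3^B|I|$, we find that
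\begin{equation}\label{incr}
\int_{\TT^3}\frac{|S_j-S_{j+1}|^6}{S_{j+B}^2}\,d\theta\ll_\epsilon N^\epsilon L
\end{equation}
uniformly in $j$.

Let $J$ be the least integer with $3^J\geq2N/\eta$. Then $J\ll\log N$, and $|S_i-L|\leq\eta L/2$ for all $i\geq J$. If $|S_0-L|>\eta L$, there is consequently a largest $j<J$ with
\begin{equation}\label{jump}
|S_j-S_{j+1}|>\frac{\eta L}{2J}.
\end{equation}
By maximality, $|S_i-L|\leq\eta L$ for all $i>j$, and so $S_{j+B}\leq2L$. For each $j$, (\ref{incr}) shows that this inequality and (\ref{jump}) hold together on a set of measure
\begin{equation}
\ll_\epsilon N^\epsilon L\cdot L^2\Big(\frac{J}{\eta L}\Big)^6 .
\end{equation}
Sum over $j<J$ and absorb $J^7$ by changing $\epsilon$.
\end{proof}

\section{The equidistribution theorem}\label{secMain}

\begin{defn}
For $0<\kappa<1$, the {\em relative discrepancy of exponent $\kappa$} is
\begin{equation}
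\Delta_N^\kappa(\alpha,\beta)=\sup_{|I|\geq N^{-\kappa}}\bigg|\frac{A_N(\alpha,\beta;I)}{N|I|}-1\bigg| ,
\end{equation}
where $I$ runs over the arcs of $\TT$.
\end{defn}

If $\Delta_N^\kappa(\alpha,\beta)<1$, then no gap between the points $\alpha n^2+\beta n$, $1\leq n\leq N$, exceeds $N^{-\kappa}$.

\begin{thm}\label{main}
Let $\frac12\leq\kappa<\frac35$. Then
\begin{equation}
\lim_{N\to\infty}\ \sup_{\beta\in\TT}\Delta_N^\kappa(\alpha,\beta)=0
\end{equation}
for all $\alpha$ outside a set of Hausdorff dimension at most $\frac{6\kappa-1}{2+\kappa}<1$.
\end{thm}

\begin{thm}\label{pair}
Let $0<\kappa<\frac34$. Then $\Delta_N^\kappa(\alpha,\beta)\to0$ for almost every $(\alpha,\beta)\in\TT^2$.
\end{thm}

As in Vinogradov's method, one exceptional polynomial produces many others, by shifting the variable and perturbing the coefficients. In what follows $\kappa$ and $\eta\in(0,1)$ are fixed, and implied constants may depend on them. The parameter $X$ runs through large powers of two, and
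\begin{equation}
\delta=X^{-\kappa}.
\end{equation}
We say that $(\alpha,\beta)$ is {\em $X$-exceptional} if $\Delta_N^\kappa(\alpha,\beta)>\eta$ for some $N\in[X,2X]$. Since $\eta$ may be taken from a sequence tending to zero, it suffices to estimate the set of parameters that are $X$-exceptional for infinitely many $X$.

\begin{lem}\label{stable}
There are a constant $c\in(0,\frac12)$ and a finite set $\scrF$ of pairs $(U,V)$ of compact intervals of positive length, depending only on $\eta$, with the following property. If $(\alpha,\beta)$ is $X$-exceptional, then there are $\gamma\in\TT$ and $(U,V)\in\scrF$ such that
\begin{equation}\label{bad}
\Big|\#\{n\in\ZZ\cap XU:\ P_\theta(n)\in\delta V+\ZZ\}-\delta X|U||V|\Big|>\frac\eta2\,\delta X|U||V|
\end{equation}
for every polynomial of the form
\begin{equation}\label{pert}
P_\theta(n)=P_{(\alpha,\beta,\gamma)}(n+h)+r_2n^2+r_1n+r_0,
\end{equation}
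where $h\in\ZZ$, $|h|\leq cX$ and $|r_i|\leq c\delta X^{-i}$.
\end{lem}

\begin{proof}
Let $\scrF$ consist of all pairs of intervals with distinct endpoints in $c\ZZ\cap[-3,3]$. An arc of length at least $N^{-\kappa}$ is a disjoint union of arcs with lengths in $[N^{-\kappa},2N^{-\kappa}]$. Hence there are $N=\nu X$ and an arc $I$ of length $\ell\delta$, with $1\leq\nu\leq2$ and $\frac12\leq\ell\leq2$, such that
\begin{equation}
\big|A_N(\alpha,\beta;I)-\nu\ell\delta X\big|>\eta\nu\ell\delta X .
\end{equation}
Let $-\gamma$ be the midpoint of $I$. Note that $|r_2n^2+r_1n+r_0|\leq13c\delta$ for $|n|\leq3X$.

If $A_N(\alpha,\beta;I)$ is too large, take the smallest admissible intervals with
\begin{equation}
U\supset[-c,\nu+c],\qquad V\supset[-\tfrac\ell2-14c,\tfrac\ell2+14c].
\end{equation}
Whenever $n$ is counted by $A_N$, the integer $n-h$ is then counted in (\ref{bad}). If $A_N(\alpha,\beta;I)$ is too small, take the largest admissible intervals with
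\begin{equation}
U\subset[2c,\nu-c],\qquad V\subset[-\tfrac\ell2+14c,\tfrac\ell2-14c].
\end{equation}
Whenever $n$ is counted in (\ref{bad}), the integer $n+h$ is then counted by $A_N$. In both cases $|U||V|=\nu\ell+O(c)$ with an absolute constant, which gives (\ref{bad}) for small $c$.
\end{proof}

Let $\scrB_X$ be the set of $\theta\in\TT^3$ that satisfy (\ref{bad}) for some $(U,V)\in\scrF$. The interval $XU$ contains $X|U|+O(1)$ integers. Theorem \ref{dev}, with $\eta/4$ in place of $\eta$, therefore yields
\begin{equation}\label{BX}
\meas\scrB_X\ll_\epsilon X^\epsilon(\delta X)^{-3}=X^{3\kappa-3+\epsilon}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the condition
\begin{equation}\label{dioph}
\|2h\alpha\|>\delta/X\qquad\text{for all } 1\leq h\leq X .
\end{equation}
If it fails for infinitely many $X$, then either $\alpha$ is rational, or $\|2h\alpha\|\leq h^{-1-\kappa}$ for infinitely many $h$. For each $h$ this last inequality defines $2h$ arcs of length $h^{-2-\kappa}$. Such $\alpha$ thus form a set of Hausdorff dimension at most $\frac2{2+\kappa}\leq\frac{6\kappa-1}{2+\kappa}$, and may be discarded.

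Let $\scrE_X$ be the set of $\alpha$ that satisfy (\ref{dioph}) and for which $(\alpha,\beta)$ is $X$-exceptional for some $\beta$. Put $\rho=c\delta X^{-2}$. Take $\alpha\in\scrE_X$ and any $\alpha'$ with $\|\alpha'-\alpha\|\leq\rho$. For each integer $h\in[0,cX]$, the polynomials (\ref{pert}) with leading coefficient $\alpha'$ fill a rectangle of area $4c^2\delta^2/X$ in the two remaining coefficients. Its linear coefficients lie within $c\delta/X$ of $\beta+2h\alpha$, so these rectangles are disjoint by (\ref{dioph}). By Lemma \ref{stable}, the slice of $\scrB_X$ above $\alpha'$ has area at least $4c^3\delta^2$.

Fubini's theorem and (\ref{BX}) show that the $\rho$-neighbourhood of $\scrE_X$ has measure $O_\epsilon(X^{5\kappa-3+\epsilon})$. A maximal $\rho$-separated subset of $\scrE_X$ hence has $O_\epsilon(X^{6\kappa-1+\epsilon})$ points, and $\scrE_X$ is covered by as many arcs of length $2\rho\leq X^{-2-\kappa}$. If $s>\frac{6\kappa-1}{2+\kappa}$ and $\epsilon$ is small, then
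\begin{equation}
\sum_{X=2^j}X^{6\kappa-1+\epsilon}X^{-(2+\kappa)s}<\infty .
\end{equation}
Thus $\limsup_X\scrE_X$ has $s$-dimensional Hausdorff measure zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pair}]
By Lemma \ref{stable} with $h=r_1=r_2=0$, the slice of $\scrB_X$ above an $X$-exceptional pair $(\alpha,\beta)$ has length at least $2c\delta$. In view of (\ref{BX}), these pairs lie in a set of measure $O_\epsilon(X^{4\kappa-3+\epsilon})$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\section{The monomial case}\label{secMono}

For $\beta=0$ we can go beyond Theorem \ref{main} by means of the transformation law of theta sums at rational points.

\begin{thm}\label{mono}
Let $0<\kappa<\frac23$. Then $\Delta_N^\kappa(\alpha,0)\to0$ for almost every $\alpha$.
\end{thm}

We keep the notation of Sect.~\ref{secMain}, fix $0<\epsilon<\frac1{20}$, and put
\begin{equation}
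\rho=c\delta X^{-2},\qquad Q=X^{1+\epsilon}\delta^{-1/2},\qquad K=X^{4\epsilon}\delta^{-1}.
\end{equation}
Then $\rho Q^2=cX^{2\epsilon}$ and $K<X<Q$. The letter $q$ denotes a prime in $(Q,2Q]$. Three lemmas are needed. The first is a simple case of Jutila's method of overlapping arcs \cite{Jutila}. Passing from $\alpha$ to a nearby fraction is also the approach of \cite{RSZ}, \cite{TW}.

\begin{lem}\label{cover}
Outside a set of measure $O_\epsilon(X^{-\epsilon})$, every $\alpha\in\TT$ lies within $\rho$ of a fraction $a/q$ with $1\leq a<q$.
\end{lem}

\begin{proof}
Let $v(\alpha)$ be the number of pairs $(q,a)$ with $0\leq a<q$ and $\|\alpha-a/q\|\leq\rho$. Its mean is $2\rho\sum_q q\gg\rho Q^2/\log Q$. For $h\neq0$ its Fourier coefficients satisfy
\begin{equation}
|\widehat v(h)|\leq\min\{2\rho,|h|^{-1}\}\sum_{q\mid h}q\leq2Q\min\{2\rho,|h|^{-1}\}\log|h| ,
\end{equation}
so its variance is $O(\rho Q^2\log^2X)$. By Chebyshev's inequality, $v$ vanishes on a set of measure $O(X^{-2\epsilon}\log^4X)$. The terms with $a=0$ affect only an arc of length $2\rho$.
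\end{proof}

The second lemma uses a theorem of Heath-Brown \cite[Th.~3]{HB}: a ternary integral form of degree $d$ that is irreducible over $\QQ$ has $O_{d,\epsilon}(K^{2/d+\epsilon})$ primitive integer zeros in $[-K,K]^3$, uniformly in its coefficients. Summing over common factors, we see that for $d\geq2$ there are $O_{d,\epsilon}(K^{1+\epsilon})$ integer zeros in total.

\begin{lem}\label{count}
The number $Z$ of integer solutions of
\begin{equation}
\sum_{i=1}^4k_i=0,\qquad \sum_{i=1}^4\frac{m_i^2}{k_i}=0,\qquad 0<|k_i|\leq K,\quad |m_i|\leq K^{1/2},
\end{equation}
is $O_\epsilon(K^{3+\epsilon})$.
\end{lem}

\begin{proof}
For fixed $m=(m_1,\ldots,m_4)$, regard
\begin{equation}\label{Fm}
F_m(k)=k_1k_2k_3k_4\sum_{i=1}^4\frac{m_i^2}{k_i}
\end{equation}
as a cubic form on the projective plane $\sum k_i=0$. Call $m$ degenerate if $F_m$ vanishes on a line other than the four lines $k_i=0$.

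On such a line the $k_i$ are nonzero linear forms, not all proportional. Group them into proportionality classes. Reciprocals of pairwise non-proportional forms are linearly independent, so the sum of $m_i^2/k_i$ over each class vanishes. No class has three elements, because $\sum k_i=0$. If there are two classes of two elements, say $\{1,2\}$ and $\{3,4\}$, then $k_1+k_2=-(k_3+k_4)$ must vanish, and hence $m_1^2=m_2^2$ and $m_3^2=m_4^2$. Otherwise at least two classes are singletons, and two of the $m_i$ are zero. There are thus $O(K)$ degenerate $m$. The same argument on a generic line shows that $F_m$ vanishes identically only for $m=0$.

The vector $m=0$ contributes $O(K^3)$ to $Z$, and every other degenerate $m$ contributes $O(K^2)$. For each of the $O(K^2)$ remaining $m$, a solution $k$ is a zero of an irreducible factor of $F_m$ of degree two or three. There are $O_\epsilon(K^{1+\epsilon})$ such $k$.
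\end{proof}

\begin{lem}\label{fourth}
For real-valued $\phi,g\in C_c^\infty(\RR)$ let
\begin{equation}
W(\alpha,\gamma)=\sum_{n\in\ZZ}\phi\Big(\frac nX\Big)\bigg(\sum_{j\in\ZZ}g\Big(\frac{\alpha n^2+\gamma+j}\delta\Big)-\delta\int_\RR g(t)\,dt\bigg).
\end{equation}
Then
\begin{equation}\label{four}
\sum_q\sum_{a=1}^{q-1}\int_\TT W(a/q,\gamma)^4\,d\gamma\ll_{\phi,g,\epsilon}\delta X^{4+20\epsilon}.
\end{equation}
\end{lem}

\begin{proof}
With $\widehat g(y)=\int g(t)e(-ty)\,dt$, Poisson summation gives
\begin{equation}
W(\alpha,\gamma)=\delta\sum_{k\neq0}\widehat g(\delta k)\,e(k\gamma)\,\Theta(k\alpha),\qquad
\Theta(x)=\sum_{n\in\ZZ}\phi\Big(\frac nX\Big)e(n^2x).
\end{equation}
The terms with $|k|>K$ contribute $O_A(X^{-A})$ for every $A$. For the others $q\nmid k$. Poisson summation modulo $q$ and completion of the square then yield
\begin{equation}
\Theta\Big(\frac{ka}q\Big)=\frac{X\tau_q}{q}\Big(\frac{ka}q\Big)\sum_{m\in\ZZ}\widehat\phi\Big(\frac{mX}q\Big)\,e\Big(-\frac{\overline{4ka}\,m^2}q\Big).
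\end{equation}
Here $\tau_q=\sum_{r\bmod q}e(r^2/q)$ has modulus $\sqrt q$, the factor before the sum is a Legendre symbol, and the bar denotes the inverse modulo $q$. Since $K^{1/2}X/q\geq X^\epsilon/2$, the terms with $|m|>K^{1/2}$ are again negligible.

Expand the fourth power. Integration over $\gamma$ imposes $k_1+k_2+k_3+k_4=0$. The product of the four Legendre symbols does not depend on $a$. With $F_m(k)$ as in (\ref{Fm}), the sum over $a$ is
\begin{equation}
\sum_{a=1}^{q-1}e\Big(-\frac{\overline{4ak_1k_2k_3k_4}\,F_m(k)}q\Big)=
\begin{cases}q-1&\text{if } q\mid F_m(k),\\ -1&\text{otherwise.}\end{cases}
\end{equation}
If $F_m(k)=0$, the absolute values of these sums add up to $O(Q^2)$ as $q$ varies. If $F_m(k)\neq0$, then $|F_m(k)|\leq4K^4$ has $O(1)$ prime factors exceeding $Q$, and they add up to $O(Q)$. There are $O(K^5)$ pairs $(k,m)$ in all. The left side of (\ref{four}) is therefore
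\begin{equation}
\ll\frac{\delta^4X^4}{Q^2}\big(Q^2Z+QK^5\big)=\delta^4X^4\big(Z+X^{19\epsilon-1}\delta^{-9/2}\big).
\end{equation}
Lemma \ref{count} gives $Z\ll X^{13\epsilon}\delta^{-3}$, and $\delta^{-3/2}\leq X$ because $\kappa<\frac23$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mono}]
For each $(U,V)\in\scrF$, choose one pair $(\phi,g)$ of smooth compactly supported majorants of $(1_U,1_V)$, and one pair of nonnegative smooth minorants. We require in both cases that $\int\phi\int g$ is within $\frac\eta4|U||V|$ of $|U||V|$. This defines finitely many functions $W$. If (\ref{bad}) holds for $\theta=(\alpha',0,\gamma')$, then one of them satisfies $|W(\alpha',\gamma')|\gg\delta X$.

Suppose that $(\alpha,0)$ is $X$-exceptional and $\|\alpha-a/q\|\leq\rho$. By Lemma \ref{stable} with $h=r_1=0$, (\ref{bad}) holds for $\theta=(a/q,0,\gamma')$ and all $\gamma'$ in an arc of length $2c\delta$. Hence
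\begin{equation}
\sum_W\int_\TT W(a/q,\gamma')^4\,d\gamma'\gg\delta(\delta X)^4 .
\end{equation}
By Lemma \ref{fourth}, only $O_\epsilon(\delta^{-4}X^{20\epsilon})$ fractions have this property. Together with Lemma \ref{cover}, this shows that the $\alpha$ for which $(\alpha,0)$ is $X$-exceptional lie in a set of measure
\begin{equation}
\ll_\epsilon X^{-\epsilon}+\rho\,\delta^{-4}X^{20\epsilon}\ll X^{-\epsilon}+X^{3\kappa-2+20\epsilon}.
\end{equation}
For small $\epsilon$ this is summable over the powers of two, and the Borel--Cantelli lemma applies.
\end{proof}

\section{Appendix: Decoupling modulo powers of three}\label{app}

The theorem below is the congruence form of the Bourgain--Demeter decoupling theorem for the parabola \cite{BD}, and is not new. The proof is Wooley's efficient congruencing \cite{WooleyN}, in the decoupling formulation of Li \cite{Li}. The notation is that of (\ref{fdef}) and (\ref{Tdef}).

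\begin{thm}\label{dec}
For every $\lambda>0$ there is a constant $C$ such that $T(H)\leq C\,3^{\lambda H}$ for all $H\geq0$.
\end{thm}

\begin{proof}
Trivially $T(H)\leq3^{3H}$. Fix $H\geq1$ and put
\begin{equation}
\sigma_{h,\xi}=\sum_{\substack{\xi'\bmod3^H\\ \xi'\equiv\xi\bmod3^h}}\|f_{H,\xi'}\|_6^2 .
\end{equation}

We first rescale. The substitution $m=\xi+3^hl$ turns the phase in $f_{h,\xi}$, up to a term independent of $l$, into
\begin{equation}
\frac{al^2+b_1l}{9^{H-h}}+\frac{b_0l}{3^{2H-h}},\qquad\text{where } b+2a\xi=b_0+3^hb_1,\quad 0\leq b_0<3^h .
\end{equation}
For fixed $b_0$, absorb the last term into the coefficients and apply (\ref{Tdef}) with $H-h$ in place of $H$. Minkowski's inequality for the average over $b_0$ then gives
\begin{equation}\label{resc}
\|f_{h,\xi}\|_6^6\leq T(H-h)\,\sigma_{h,\xi}^3 .
\end{equation}

For $1\leq u,v\leq H$, let $M(u,v)$ be the least constant such that
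\begin{equation}
\EE\,|f_{u,\xi}|^2|f_{v,\zeta}|^4\leq M(u,v)\,\sigma_{u,\xi}\,\sigma_{v,\zeta}^2
\end{equation}
for all $(c_m)$ and all $\xi\not\equiv\zeta\bmod3$. H\"older's inequality and (\ref{resc}) show that
\begin{equation}\label{triv}
M(u,v)\leq T(H-u)^{1/3}\,T(H-v)^{2/3}.
\end{equation}

Insert $f=f_{1,0}+f_{1,1}+f_{1,2}$ in $\EE f^3\overline f^3$ and expand. The three terms whose six indices all agree are estimated by (\ref{resc}). Terms with exactly five equal indices vanish on averaging over $b$. In every other term each index occurs at most four times, so the vector of multiplicities is a convex combination of the permutations of $(4,2,0)$. By H\"older's inequality such a term has modulus at most $M(1,1)\sigma_{0,0}^3$. Thus
\begin{equation}\label{bil}
T(H)\leq T(H-1)+3^6M(1,1).
\end{equation}

Next let $u\leq2v\leq H$. The expansion of $\EE|f_{u,\xi}|^2|f_{v,\zeta}|^4$ runs over $m_1,m_4\equiv\xi\bmod3^u$ and $m_2,m_3,m_5,m_6\equiv\zeta\bmod3^v$ with
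\begin{equation}
m_1^i+m_2^i+m_3^i\equiv m_4^i+m_5^i+m_6^i\bmod9^H\qquad(i=1,2).
\end{equation}
These congruences persist when $\zeta$ is subtracted from every variable, whence $(m_1-\zeta)^2\equiv(m_4-\zeta)^2\bmod3^{2v}$. As $m_1+m_4-2\zeta$ is prime to $3$, it follows that $m_1\equiv m_4\bmod3^{2v}$. Therefore
\begin{equation}
\EE\,|f_{u,\xi}|^2|f_{v,\zeta}|^4=\sum_{\substack{\xi'\bmod3^{2v}\\ \xi'\equiv\xi\bmod3^u}}\EE\,|f_{2v,\xi'}|^2|f_{v,\zeta}|^4 .
\end{equation}
By Cauchy's inequality each summand is at most $(\EE|f_{v,\zeta}|^2|f_{2v,\xi'}|^4)^{1/2}\|f_{v,\zeta}\|_6^3$. With (\ref{resc}) we conclude that
\begin{equation}\label{iter}
M(u,v)\leq M(v,2v)^{1/2}\,T(H-v)^{1/2}.
\end{equation}

Choose $j\geq1$ with $3^{-\lambda}+3^{6-\lambda j/2}\leq1$, and then $C$ such that the assertion holds for $H<2^j$. Let $H\geq2^j$, and assume the assertion for all smaller values. Put $\mu(u,v)=M(u,v)/(C3^{\lambda H})$. Then $\mu(u,v)\leq1$ by (\ref{triv}), while (\ref{iter}) gives $\mu(u,v)\leq3^{-\lambda v/2}\mu(v,2v)^{1/2}$. Applying this with $v=1,2,\ldots,2^{j-1}$ yields $\mu(1,1)\leq3^{-\lambda j/2}$. Hence, by (\ref{bil}),
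\begin{equation}
T(H)\leq C\,3^{\lambda H}\big(3^{-\lambda}+3^{6-\lambda j/2}\big)\leq C\,3^{\lambda H},
\end{equation}
which closes the induction.
\end{proof}

\end{document}
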